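\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hull}{\widehat{\Pi}}
\newcommand{\Wbar}{\overline{W}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MC}{MC}

\title{Integral cochain algebras and homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the associative algebra of integral cochains determines a simply connected finite complex up to a finite number of homotopy types, bounded only in terms of the dimension and the number of generators of the homology. Away from an explicit set of small primes it is a complete invariant. We obtain similar bounds for maps and, adding Pontryagin classes, for diffeomorphism types of manifolds.
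\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Kadeishvili's minimal models \cite{K80} replace the cochain algebra of a space, with coefficients in a field, by a sequence of operations on its cohomology. Over $\Q$, the commutative version of these models classifies simply connected rational homotopy types of finite type \cite{K08}. Campos, Petersen, Robert-Nicoud, and Wierstra \cite{CPRW}, following Saleh's work on formality \cite{Saleh}, showed that commutativity is superfluous here: the associative algebra $C^*(X;\Q)$ already determines the rational homotopy type of $X$.

Minimal models over $\Z$ were constructed by Sagave \cite{Sagave} for associative algebras, and Maes and Muro \cite{MM} developed the theory for algebras over Koszul operads. Such a model retains the quasi-isomorphism type of the algebra \cite[\S7]{MM}. This raises the question of how much of $X$ is recorded by the minimal model of $C^*(X;\Z)$. Mandell \cite{Mandell} proved that the $E_\infty$-algebra $C^*(X;\Z)$ determines any nilpotent space of finite type. The associative algebra does not, since it misses Steenrod operations, e.g.~it cannot tell $\Sigma\mathbb{C}P^2$ from $S^3\vee S^5$.

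In this paper we show that the loss is finite and uniformly bounded. Let $X$ be a simply connected finite complex of dimension $\leq d$ whose reduced homology is a direct sum of $b$ cyclic groups. We prove in Theorem \ref{main} that the simply connected finite complexes $Y$ with $C^*(Y;\Z)$ quasi-isomorphic to $C^*(X;\Z)$ as an associative algebra fall into at most
\[K^{b^d}\]
homotopy types, where $K$ only depends on $d$. Neither the order of the torsion nor the size of the cup and Massey products enters the bound. It holds even if we count homotopy types together with the induced isomorphism in cohomology, and in this form $b^d$ cannot be replaced with a power of $b$ lower than $b^{d-2}$ when $d\geq 5$ (Example \ref{lower}).

The ambiguity is concentrated at small primes. If $p$ is a prime and $(p-1)!$ is invertible in $R\subset\Q$, then the associative algebra $C^*(X;R)$ is a complete invariant of the $R$-local homotopy type for $r$-connected finite complexes of dimension at most
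\[\min(rp+1,\,r+2p-2),\]
see Theorem \ref{large}. This range is optimal for $r\geq2$ (Example \ref{sharp}).

We give two further results in \S\ref{maps_section}. The integral cochain algebra and the Pontryagin classes determine a closed simply connected smooth manifold of dimension $d\geq 5$ up to $K^{b^d}$ diffeomorphism types (Theorem \ref{manifolds}). Moreover, the cochain algebra functor is uniformly finite-to-one on homotopy classes of maps to a simply connected finite complex (Theorem \ref{maps}). For arbitrary fundamental groups we do not bound the number of homotopy types, but we do bound the number of possibilities for each stage of the lower central series tower, and in particular for each nilpotent quotient $\pi_1/\Gamma_{c+1}\pi_1$ (Theorem \ref{stages}).

Classification up to finite ambiguity goes back to Sullivan \cite[\S10 and Theorem 13.1]{Sullivan}. His invariants are a minimal model in characteristic zero, several lattices, and a bound on torsion. For manifolds they were simplified by Kreck and Triantafillou \cite{KT} and, in the highly connected case, by Crowley and Nordstr\"om \cite[Theorem 1.9]{CN}. Mere finiteness in Theorem \ref{main} should also be accessible by combining Sullivan's arithmetic methods with \cite{CPRW}. Uniformity is a different matter, because it is false for the rational homotopy type, even when we add the integral cohomology ring (Example \ref{unbounded}). Likewise, rationalization is finite-to-one on homotopy classes of maps, but with fibers of unbounded size, see Manin and Weinberger \cite{MW}.

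Our proofs use neither arithmetic groups nor commutative models. We embed each quotient $GX/\Gamma_{c+1}GX$ of Kan's loop group in a slightly bigger simplicial group, its hull, obtained by allowing denominators which only depend on $c$. The key fact is that the homotopy type of the hull is an invariant of the associative cochain algebra (Theorem \ref{hull_invariant}). Indeed, cochains determine the truncated group ring of $GX$ up to homotopy (\S\ref{twisting_section}), hence up to isomorphism after stabilization (\S\ref{simplicial_section}), and an isomorphism of truncated group rings has a natural polar decomposition, one of whose factors is an isomorphism of hulls (\S\ref{free_section}). It then remains to count the simplicial nilpotent groups with a given hull. The proof that the polar decomposition is natural adapts the leading term argument of \cite[\S1]{CPRW}, and the use of the Poincar\'e--Birkhoff--Witt splitting also comes from there.

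Throughout the paper, $R$ is a subring of $\Q$. Algebras are associative and need not be unital. Two differential graded algebras are \emph{quasi-isomorphic} if they are connected by a zigzag of multiplicative quasi-isomorphisms. We do not ask these to preserve units, so our results also hold for unital zigzags. Chains and cochains are normalized, $N$ denotes the normalized complex of a simplicial module, and $\Gamma_k$ is the lower central series. We refer to \cite{GJ} for simplicial groups and to \cite{Reutenauer} for free Lie algebras.

\section{Truncated group rings of free groups}\label{free_section}

In this section we recover a free nilpotent group from its truncated group ring, in a natural way and up to bounded denominators. We fix an integer $c\geq 1$. An algebra $E$ is \emph{nilpotent} if $E^{c+1}=0$. In this case $1+E$ is a group. A \emph{small integer} is a positive integer which only depends on $c$ and has no prime factors greater than $c$.

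\begin{definition}
Given a free group $F$, of any rank, we write
\[V_R(F)=F_{\mathrm{ab}}\otimes R,\qquad \Pi(F)=F/\Gamma_{c+1}F,\qquad J_R(F)=I/I^{c+1},\]
where $I\subset R[F]$ is the augmentation ideal, and $A(F)=J_\Q(F)$. Let $\g\subset A(F)$ be the Lie subalgebra over $\Q$ generated by the elements $\log\gamma$, $\gamma\in F$, and let $\m\subset A(F)$ be the subspace spanned by the powers $\xi^k$, $\xi\in\g$, $k\geq 2$.

A \emph{Lie map} is an algebra morphism $A(F')\to A(F)$ taking $\g'$ to $\g$, hence $\m'$ to $\m$. A derivation $a$ of $A(F)$ is \emph{transverse} if $a(\g)\subset\m$.
\end{definition}

We often drop $F$ from notation. Group homomorphisms induce Lie maps.

\begin{remark}\label{magnus}
We recall some classical facts, see \cite{Reutenauer}. Let $\{x_i\}$ be a basis of $F$. The algebra $J_R\subset A$ is the free nilpotent $R$-algebra on the elements $x_i-1$. Algebra morphisms $J_R\to E$ to a nilpotent algebra correspond to homomorphisms $F\to 1+E$, and $J_R^k/J_R^{k+1}=V_R^{\otimes k}$ for $k\leq c$. By the theorems of Magnus and Witt, $\Pi$ embeds in $1+J_R$, we have $\Pi\cap(1+A^k)=\Gamma_k\Pi$, and $\Gamma_k\Pi/\Gamma_{k+1}\Pi$ is the degree $k$ part $L^k(V_\Z)$ of the free Lie ring. This is a direct summand of the abelian group $V_\Z^{\otimes k}$.

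The algebra $A$ is also free nilpotent on the elements $y_i=\log x_i$, and they generate $\g$. We grade $A=\bigoplus_{k=1}^cA_{(k)}$ by the length of monomials in the $y_i$, and we let $T=\bigoplus_{k} T_{(k)}$ be the $R$-span of these monomials. Unlike $\g$ and $\m$, the grading and $T$ depend on the basis. The exponential and logarithmic series show that
\begin{equation}\label{commensurable}
(c!)^cJ_R\subset T,\qquad (c!)^cT\subset J_R.
\end{equation}
The Poincar\'e--Birkhoff--Witt theorem yields a decomposition of graded vector spaces
\[A=\g\oplus\m,\qquad [\g,\m]\subset\m\subset A^2.\]
The projection $e\colon A\to\g$ is the first Eulerian idempotent, i.e.~the convolution logarithm of the identity \cite[\S3.2]{Reutenauer}. Therefore $c!\,e(T)\subset T$.

Since $[\g,\m]\subset\m$, any derivation taking the $y_i$ to $\m$ is transverse. A transverse derivation $a$ satisfies $a(A^k)\subset A^{k+1}$, so $\exp(a)$ is an algebra automorphism which induces the identity on $A/A^2$.
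\end{remark}

\begin{lemma}\label{polar}
There is a small integer $\kappa$, divisible by $c!$, with the following properties for all $R$ and all free groups $F,F'$ with chosen bases.
\begin{enumerate}
\item Any algebra isomorphism $f\colon A(F')\to A(F)$ factors as $f=\exp(a)h$, where $a$ is a transverse derivation and both $h$ and $h^{-1}$ are Lie maps. If $f(J_R(F'))=J_R(F)$, we can take $h$ such that $\kappa h(y_i')\in T$ for all $i$.
\item Any $u\in 1+A$ factors uniquely as $u=\exp(\mu)\exp(\xi)$ with $\mu\in\m$ and $\xi\in\g$. If $u\in 1+J_R$ then $\kappa\xi\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h_0\colon A(F')\to A(F)$ be the isomorphism of graded algebras which agrees with $f$ on indecomposables. Both $h_0$ and $h_0^{-1}$ are Lie maps. Write
\[g=fh_0^{-1}=1+g_1+\cdots+g_{c-1},\]
where $g_j$ raises the degree by $j$. We look for derivations $a=\sum_{j\geq1}a_j$ and $\ell=\sum_{j\geq 1}\ell_j$ with $g=\exp(a)\exp(\ell)$. The component of degree $j$ of this product is $a_j+\ell_j+P_j$. Here $P_j$ is a universal non-commutative polynomial in the $a_s,\ell_s$, $s<j$, with coefficients in $\frac{1}{c!}\Z$. We define the derivations $a_j$ and $\ell_j$ recursively by
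\[a_j(y_i)=(1-e)(g_j-P_j)(y_i),\qquad \ell_j(y_i)=e(g_j-P_j)(y_i).\]
The algebra morphisms $g$ and $\exp(a)\exp(\ell)$ agree on generators, so they are equal. Moreover, $a$ is transverse and $\ell(\g)\subset\g$. We take $h=\exp(\ell)h_0$.

Suppose that $f(J_R(F'))=J_R(F)$. Then $h_0(T')=T$. Let us call an operator on $A$ bounded if its product by a small integer preserves $T$. The operator $g$ is bounded by \eqref{commensurable}, hence so are the $g_j$, and $e$ is bounded too. A derivation preserves $T$ as soon as it takes the $y_i$ to $T$. The recursion has fewer than $c$ steps and its formulas only depend on $c$, so the $a_j$, the $\ell_j$, and $\exp(\ell)$ are bounded.

For (2), the component of degree $j$ of $\exp(\mu)\exp(\xi)$ is $\mu_j+\xi_j+P_j$, where $P_j$ is now evaluated on the $\mu_s,\xi_s$, $s<j$. Hence the unique solution is given by $\mu_j=(1-e)(u_j-P_j)$ and $\xi_j=e(u_j-P_j)$. The bound on denominators follows as before.
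\end{proof}

The following lemma makes the factor $h$ natural, despite the choice of bases.

\begin{lemma}\label{rigid}
Let $\varphi,\psi\colon A_1\to A_2$ be Lie maps, $A_i=A(F_i)$, and let $a_i$ be a transverse derivation of $A_i$. If $\exp(a_2)\varphi=\psi\exp(a_1)$ then $\varphi=\psi$.
\end{lemma}

\begin{proof}
We say that a linear map $u\colon A_1\to A_2$ has order $\geq j$ if $u(A_1^k)\subset A_2^{k+j}$ for all $k\geq1$. The operator $\delta(u)=a_2u-ua_1$ raises the order, and the hypothesis reads $\psi=\exp(\delta)(\varphi)$. The map $D=\delta(\varphi)$ has order $\geq 1$ and satisfies
\[D(vw)=D(v)\varphi(w)+\varphi(v)D(w),\qquad D(\g_1)\subset\m_2.\]
Assume that $D$ has order $\geq j$. Then
\[\psi-\varphi-D=\sum_{i\geq 2}\frac{1}{i!}\delta^{i-1}(D)\]
has order $\geq j+1$. Given $\xi\in\g_1$, we get $(\psi-\varphi)(\xi)-D(\xi)\in A_2^{j+2}$. The first term lies in $\g_2$ and the second one in $\m_2$. The projection onto $\m_2$ preserves $A_2^{j+2}$, so $D(\xi)\in A_2^{j+2}$. Since $\g_1$ generates $A_1$, the Leibniz rule implies that $D$ has order $\geq j+1$. By induction $D=0$, and therefore $\psi=\varphi$.
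\end{proof}

We fix $\kappa$ as in Lemma \ref{polar}. The next construction is a functorial variant of the lattice groups used in the theory of torsion-free nilpotent groups, compare \cite[Chapter 6]{Segal}.

\begin{definition}
The \emph{hull} of a free group $F$ is the group
\[\hull_R(F)=(1+\Lambda)\cap\exp(\g),\qquad\text{where}\quad \Lambda=\sum_{k\geq 1}\kappa^{1-k}J_R^k\subset A.\]
We filter it by the central series $\hull_{R,k}=\hull_R\cap(1+A^k)$. This defines a functor from free groups to filtered groups, and $\Pi\subset\hull_R$.
\end{definition}

\begin{lemma}\label{graded}
We have $\Lambda=\bigoplus_k\kappa^{1-k}T_{(k)}$ and $\hull_R=\exp(\Lambda\cap\g)$. Moreover,
\[\hull_{R,k}/\hull_{R,k+1}=\kappa^{1-k}L^k(V_R)\subset V_\Q^{\otimes k},\qquad 1\leq k\leq c.\]
\end{lemma}

\begin{proof}
Consider the $R$-submodules of $A$ which are closed under $(v,w)\mapsto vw/\kappa$. The smallest one containing the $x_i-1$ is $\Lambda$, and the smallest one containing the $y_i$ is $\bigoplus_k\kappa^{1-k}T_{(k)}$. Since $c!$ divides $\kappa$, all such submodules are closed under $v\mapsto\exp(v)-1$ and $v\mapsto\log(1+v)$. This proves the first two formulas. The last one follows because $L^k(V_\Q)\cap V_R^{\otimes k}=L^k(V_R)$.
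\end{proof}

\begin{theorem}\label{diagrams}
Let $G$ and $G'$ be diagrams of free groups and arbitrary homomorphisms, indexed by the same small category. For any natural isomorphism of algebras $f\colon J_R(G')\to J_R(G)$ there is a natural isomorphism of groups $\hull_R(G')\to\hull_R(G)$ which induces the same map $V_R(G')\to V_R(G)$ as $f$.
\end{theorem}

\begin{proof}
We extend $f$ to rational coefficients and factor it as $f_n=\exp(a_n)h_n$ at each object $n$, by Lemma \ref{polar} (1). Let $\theta$ and $\theta'$ be the Lie maps induced by an arrow $n\to n'$ in $G$ and $G'$, respectively. The equation $f_{n'}\theta'=\theta f_n$ can be written as
\[\exp(a_{n'})\,h_{n'}\theta'h_n^{-1}=\theta\exp(a_n).\]
Hence $h_{n'}\theta'=\theta h_n$ by Lemma \ref{rigid}, i.e.~$h$ is natural.

The maps $h$ and $f$ induce the same isomorphism $\bar f\colon V_R(G')\to V_R(G)$. Thus the linear part of $h(y_i')$ lies in $T$, and the other components lie in $\kappa^{-1}T$. This shows that $h(y'_i)\in\Lambda$, so $h(\Lambda')\subset\Lambda$ by Lemma \ref{graded}. Since $h$ is a Lie map, it restricts to a filtered homomorphism between the hulls. On filtration quotients it is given by the isomorphisms $L^k(\bar f)$, so it is an isomorphism.
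\end{proof}

We need the following consequence of Lemma \ref{polar} (2) in order to deal with maps.

\begin{proposition}\label{retraction}
There is a map of sets $\rho\colon 1+J_R(F)\to\hull_R(F)$, natural in $F$, such that $\rho(\gamma u\gamma')=\gamma\rho(u)\gamma'$ for all $\gamma,\gamma'\in\Pi(F)$.
\end{proposition}

\begin{proof}
We define $\rho(\exp(\mu)\exp(\xi))=\exp(\xi)$. The linear part of $\xi$ is that of $u$, so it lies in $T$, and $\kappa\xi\in T$. Hence $\xi\in\Lambda\cap\g$. Naturality follows from the uniqueness of the factorization. So does the equation, because $\exp(\g)$ is a group containing $\Pi$ and conjugation by $\gamma$ preserves $\m$.
\end{proof}

\section{Simplicial groups with a given hull}\label{simplicial_section}

We now apply the previous functors degreewise to free simplicial groups, i.e.~degreewise free ones with bases closed under degeneracies. These are cofibrant. We first turn weak equivalences of truncated group rings into isomorphisms, and then we count the simplicial nilpotent groups which share a hull.

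\begin{definition}
A simplicial group $P$ is \emph{elementary} if it is the reduced free group on a wedge of pointed simplicial sets of the form $\Delta^n/\Lambda^n_0$, $n\geq 1$.
\end{definition}

\begin{remark}\label{elementary}
If $P$ is elementary, $NV_R(P)$ is a direct sum of complexes $R\xrightarrow{1}R$. Any non-negatively graded acyclic complex of free $R$-modules arises in this way. The simplicial module $V_R(P)$ is projective, and $J_R(P)$ is the free nilpotent algebra on it.

For $G$ a free simplicial group, the inclusion $V_R(G)\to V_R(G*P)$ is a simplicial homotopy equivalence. Degreewise functors such as $L^k$ preserve these. By Remark \ref{magnus} and Lemma \ref{graded}, the inclusion $G\to G*P$ and the projection $G*P\to G$ induce weak equivalences on $\Pi$ and on $\hull_R$.
\end{remark}

The next result is a version of Schanuel's lemma.

\begin{proposition}\label{stabilization}
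Let $G$ and $G_i$ be free simplicial groups, where $i$ runs over a set. Let $f_i\colon J_R(G)\to J_R(G_i)$ be morphisms of simplicial algebras inducing weak equivalences $\varphi_i\colon V_R(G)\to V_R(G_i)$ on indecomposables. Then there are elementary simplicial groups $P$ and $P_i$ and isomorphisms
\[J_R(G*P)\cong J_R(G_i*P_i),\qquad \hull_R(G*P)\cong\hull_R(G_i*P_i),\]
such that the induced composite $V_R(G)\to V_R(G*P)\cong V_R(G_i*P_i)\to V_R(G_i)$ is $\varphi_i$.
\end{proposition}

\begin{proof}
We drop $R$ from notation. Take $P$ so large that there are maps $V(P)\to V(G_i)$ which are surjective on normalized chains in positive degrees. They lift to $J(G_i)$ by projectivity. Since $J(G*P)$ is the coproduct of the nilpotent algebras $J(G)$ and $J(P)$, we obtain extensions $f_i^+\colon J(G*P)\to J(G_i)$ of the $f_i$. The induced map $\varphi_i^+\colon V(G*P)\to V(G_i)$ is a weak equivalence. It is surjective on normalized chains in positive degrees and on $\pi_0$, hence it is surjective.

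The kernel $W_i$ of $\varphi_i^+$ is acyclic and degreewise free, so $W_i=V(P_i)$ with $P_i$ elementary. Moreover, there is a retraction $r_i\colon V(G*P)\to W_i$, because $NW_i$ is contractible and degreewise a direct summand. Regard $W_i$ as an algebra with zero product and consider the algebra morphisms
\[J(G*P)\xrightarrow{(f_i^+,r_i)}J(G_i)\times W_i\longleftarrow J(G_i*P_i),\]
the second one being given by the obvious projections. We filter by powers. On filtration quotients, the second morphism is an isomorphism for $k=1$ and the projection $(V(G_i)\oplus W_i)^{\otimes k}\to V(G_i)^{\otimes k}$ for $2\leq k\leq c$. Hence it is a surjective weak equivalence, and $E\mapsto 1+E$ takes it to a trivial fibration of simplicial groups. As $G*P$ is cofibrant, the first morphism lifts to $J(G*P)\to J(G_i*P_i)$. The lift induces the isomorphism $(\varphi_i^+,r_i)$ on indecomposables, and its tensor powers on the other filtration quotients, so it is an isomorphism. We finally apply Theorem \ref{diagrams}.
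\end{proof}

For the rest of this section $R=\Z$. Given a degreewise free simplicial abelian group $V$, we write
\[Q_k(V)=\kappa^{1-k}L^k(V)/L^k(V)\cong L^k(V)\otimes\Z/\kappa^{k-1},\qquad n_c(V)=\prod_{k=2}^c\big|[V,Q_k(V)]\big|.\]
Here $[-,-]$ denotes homotopy classes of simplicial homomorphisms, i.e.~chain homotopy classes of maps between normalized complexes. The cardinal $n_c(V)$ only depends on the homotopy type of $V$.

\begin{definition}
Let $G$ be a free simplicial group, $V=V_\Z(G)$, and $\hull=\hull_\Z(G)$, so $\hull/\hull_2=V$. A \emph{lattice} in $\hull$ is a homomorphism $j\colon G'\to\hull$ from a free simplicial group such that the composite $\bar j\colon G'\to V$ induces an isomorphism $V_\Z(G')\cong V$. Two lattices with sources $G'$ and $G''$ are \emph{equivalent} if there is an isomorphism $\Pi(G')\cong\Pi(G'')$ over $V$.
\end{definition}

\begin{proposition}\label{count}
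There are at most $n_c(V)$ equivalence classes of lattices in $\hull$.
\end{proposition}

\begin{proof}
A lattice $j$ factors through $\Pi(G')$. It induces a map between the graded Lie rings associated to the central series, which is an isomorphism in degree $1$. In degree $k$ it can therefore be identified with the inclusion $L^k(V)\subset\kappa^{1-k}L^k(V)$. Hence $\Pi(G')$ is isomorphic over $V$ to the image $H=j(G')$, and the image of $H\cap\hull_k$ in $\hull_k/\hull_{k+1}$ is $L^k(V)$.

For $2\leq k\leq c+1$, we construct a set $\Sigma_k$ of at most $\prod_{i=2}^{k-1}|[V,Q_i(V)]|$ simplicial subgroups of $\hull$ with the following property. Any lattice $j$ can be replaced with a lattice $j'$, with the same source and $\bar j'=\bar j$, such that $j'(G')\hull_k\in\Sigma_k$. The case $k=c+1$ proves the proposition. We start with $\Sigma_2=\{\hull\}$.

Suppose we have $\Sigma_k$, $k\leq c$. Fix $S\in\Sigma_k$ and consider the lattices with $H\hull_k=S$, if any. We work in $\hull/\hull_{k+1}$ and denote the images of $H$ and $S$ by $\bar H$ and $\bar S$. The subgroup $Z=\hull_k/\hull_{k+1}$ is central, and
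\[\bar HZ=\bar S,\qquad \bar H\cap Z=L^k(V).\]
Choose one of these lattices, with image $H_0$. There is a unique homomorphism $\chi\colon\bar S\to Z/L^k(V)=Q_k(V)$ which vanishes on $\bar H_0$ and is the projection on $Z$. For each of our lattices, $\chi j=\lambda_j\bar j$ for a unique $\lambda_j\colon V\to Q_k(V)$. If $q\colon\bar S\to V$ is the projection, then
\begin{equation}\label{graph}
\bar H=\{s\in\bar S\;;\;\chi(s)=\lambda_jq(s)\}.
\end{equation}
Indeed, the inclusion $\subset$ is clear. Conversely, if $s=hz$ satisfies the equation, with $h\in\bar H$ and $z\in Z$, then $\chi(z)=0$, so $z\in L^k(V)\subset\bar H$.

Let $\lambda$ be any map homotopic to $\lambda_j$. Since $NV$ is degreewise free, a chain null-homotopy of $\lambda-\lambda_j$ lifts to $NZ$. Hence $\lambda-\lambda_j$ lifts to a null-homotopic map $\mu\colon V\to Z$. The formula $\gamma\mapsto j(\gamma)\cdot\mu\bar j(\gamma)$ defines a homomorphism $G'\to\hull/\hull_{k+1}$, since $Z$ is central, and it is homotopic through homomorphisms to the reduction of $j$. As $G'$ is cofibrant and $\hull\to\hull/\hull_{k+1}$ is a fibration, it lifts to a homomorphism $j'\colon G'\to\hull$. This is a lattice which agrees with $j$ modulo $\hull_k$, and $\lambda_{j'}=\lambda$.

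We can therefore arrange that $\lambda_j$ belongs to a fixed set of representatives of $[V,Q_k(V)]$. By \eqref{graph}, this leaves at most $|[V,Q_k(V)]|$ possibilities for $H\hull_{k+1}$ for each $S$. They form $\Sigma_{k+1}$.
\end{proof}

\begin{lemma}\label{size}
Suppose that $\pi_*V$ is a direct sum of $b\geq 1$ homogeneous cyclic groups. For each $j\geq 0$ there is a constant $K$, only depending on $j$ and $c$, such that $|\pi_jQ_k(V)|\leq K^{b^c}$ for all $k\leq c$, and $|\pi_jQ_k(V)|\leq K^{b^j}$ if $\pi_0V=0$.

If moreover $\pi_jV$ vanishes for $j\geq d$ and is free for $j=d-1$, then there is a constant $K$, only depending on $c$ and $d$, such that $n_c(V)\leq K^{b^{c+1}}$, and $n_c(V)\leq K^{b^d}$ if $\pi_0V=0$.
\end{lemma}

\begin{proof}
We can assume that $V=V_1\oplus\cdots\oplus V_b$, where each $NV_i$ is a shift of either $\Z$ or the standard resolution $\Z\to\Z$ of a finite cyclic group. In simplicial degree $j$, each $V_i$ has rank $\leq 2^j$. Hence $Q_k(V)_j$ is a $\Z/\kappa^{k-1}$-module with at most $(2^jb)^k$ generators. This gives the first bound.

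We have $Q_k(V)=\bigoplus_SQ_S$, where $S$ runs over the non-empty subsets of $\{1,\dots,b\}$ and $Q_S$ is spanned by the brackets which involve exactly the summands $V_i$, $i\in S$. The group $Q_S$ is the diagonal of an $|S|$-fold simplicial abelian group. If $\pi_0V=0$ then all $V_i$ vanish in degree $0$, so this multisimplicial group vanishes whenever one index is $0$. By the Eilenberg--Zilber theorem, $\pi_jQ_S=0$ for $|S|>j$. There are at most $b^j$ remaining subsets, and for each of them $(Q_S)_j$ has at most $(2^jj)^k$ generators. This gives the second bound.

Under the last hypothesis, $NV$ has total rank $\leq 2b$ and is concentrated in degrees $\leq d-1$. Its filtration by degrees shows that $|[V,Q]|\leq\max_{j\leq d-1}|\pi_jQ|^{2b}$ for any $Q$. The bounds for $n_c(V)$ follow.
\end{proof}

\section{Twisting cochains}\label{twisting_section}

Here we relate the cochain algebra of a reduced simplicial set $X$ to the truncated group ring of its Kan loop group $GX$, and we deduce that the hull is an invariant of the former.

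\begin{definition}
A \emph{filtered algebra} is a differential graded algebra $\A$, with differential of degree $-1$, equipped with a finite filtration by subcomplexes $\A=F^1\supset\cdots\supset F^{c+1}=0$ such that $F^iF^j\subset F^{i+j}$. We write
\[\MC(\A)=\{t\in\A_{-1}\;;\;dt+t^2=0\}.\]
The \emph{gauge group} $1+\A_0$ acts on this set by $g\cdot t=gtg^{-1}-(dg)g^{-1}$.
\end{definition}

The class of $t$ in $H_{-1}(\A/F^2)$ only depends on its orbit. The following invariance lemma is well known, compare \cite[Theorem 2.4]{GM} for Lie algebras in characteristic zero. We include a proof over our ground ring.

\begin{lemma}\label{invariance}
A morphism of filtered algebras $\phi\colon\A\to\B$ which is a quasi-isomorphism on filtration quotients induces a bijection between the sets of gauge orbits of $\MC(\A)$ and $\MC(\B)$.
\end{lemma}

\begin{proof}
We write $\equiv$ for congruence modulo $F^{k+1}$. By hypothesis, given $x\in F^k\A$ and $y\in F^k\B$ with $dx\equiv0$ and $\phi(x)\equiv dy$, there are $x'\in F^k\A$ and $y'\in F^k\B$ with
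\[x\equiv dx',\qquad y\equiv\phi(x')+dy'.\]

Let $t\in\MC(\B)$. Suppose we have $s\in\A_{-1}$ such that $x=ds+s^2$ and $y=\phi(s)-t$ lie in $F^k$. For $k=1$ we can take $s=0$. Then $dx=xs-sx\equiv0$ and $\phi(x)\equiv dy$. We replace $s$ with $s-x'$ and $t$ with $(1-y')\cdot t\equiv t+dy'$. The new $x$ and $y$ lie in $F^{k+1}$. Surjectivity follows by induction.

Now let $s,s'\in\MC(\A)$ and $g\cdot\phi(s)=\phi(s')=t$. Suppose that $x=s'-s$ and $y=1-g$ lie in $F^k$, as is the case for $k=1$. Again $dx\equiv0$ and $\phi(x)\equiv dy$. The element $z=1+dy'+ty'+y't$ satisfies $dz=zt-tz$, so it fixes $t$. We replace $s$ with $(1-x')\cdot s\equiv s+dx'$ and $g$ with $zg(1-\phi(x'))^{-1}\equiv 1$. The equation $g\cdot\phi(s)=t$ still holds, and the new $x$ and $y$ lie in $F^{k+1}$. This proves injectivity.
\end{proof}

Let $C_*(X)=C_*(X;R)$ carry the Alexander--Whitney diagonal. If $E$ is a nilpotent simplicial algebra, $NE$ is a filtered algebra with the shuffle product and $F^k=N(E^k)$. So is $\Hom(C_*(X),NE)$ with the convolution product. A \emph{twisting cochain} is an element of $\MC(\Hom(C_*(X),NE))$. It vanishes on $C_0(X)$ for degree reasons.

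\begin{remark}\label{szczarba}
Let $\tau\colon X_{n+1}\to (GX)_n$ be the universal twisting function. Szczarba \cite{Szczarba} constructed a twisting cochain $C_*(X)\to C_*(GX)$, natural in the reduced simplicial set $X$, see also \cite[\S1.4]{HT}. With our sign convention it takes an edge $x$ to $1-\tau(x)^{-1}$. It has values in the normalized complex of the augmentation ideal, so it induces a natural twisting cochain
\[t_X\colon C_*(X)\To NJ_R(GX).\]

Its \emph{linear part} $C_*(X)\to NV_R(GX)$ is $x\mapsto[\tau(x)]$. Indeed, this formula defines an isomorphism of degree $-1$ from the reduced chain complex of $X$. By naturality, applied to the quotient of $\Delta^n$ by its vertices, the linear part is a scalar multiple of it in each degree $n$. The scalar is $1$ for $n=1$. It does not depend on $n$, since both maps are compatible with differentials and the top simplex of that quotient has non-trivial boundary for $n\geq 2$. We use this isomorphism to identify reduced cochains on $X$ with cochains on $NV_R(GX)$.
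\end{remark}

\begin{proposition}\label{represent}
For any nilpotent simplicial $R$-algebra $E$, the map $f\mapsto N(f)t_X$ is a bijection from the set of algebra morphisms $J_R(GX)\to E$ to the set of twisting cochains $C_*(X)\to NE$.
\end{proposition}

\begin{proof}
A twisting cochain is a family of elements of $E$, one for each non-degenerate simplex of positive dimension, subject to equations built from the simplicial operators and the algebra operations. Hence twisting cochains are represented by a nilpotent simplicial algebra $U$, given by generators and relations, and $t_X$ corresponds to a morphism $u\colon U\to J_R(GX)$. By Remark \ref{szczarba} and the Dold--Kan correspondence, the statement holds when $E$ has zero product. This means that $u$ is an isomorphism on indecomposables.

A morphism of nilpotent algebras which is surjective on indecomposables is surjective. Thus $u$ is surjective, and it has a multiplicative section in each simplicial degree because $J_R(GX)$ is degreewise free. These sections are surjective for the same reason, so $u$ is an isomorphism.
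\end{proof}

We say that a space is \emph{$R$-finite} if $\bigoplus_nH_n(X;R)$ is a finitely generated $R$-module. We model connected spaces by reduced simplicial sets. This does not change the quasi-isomorphism type of their cochain algebras.

\begin{definition}
Given connected $R$-finite spaces $X$ and $Y$, a \emph{marking} is an isomorphism $\alpha\colon H^*(X;R)\to H^*(Y;R)$ induced by a zigzag of quasi-isomorphisms of differential graded $R$-algebras between $C^*(X;R)$ and $C^*(Y;R)$.
\end{definition}

\begin{remark}\label{functorD}
If $X$ is $R$-finite then $C_*(X)$ is homotopy equivalent to a bounded complex of finitely generated free modules. Hence the natural map
\begin{equation}\label{dualization}
W\otimes C^*(X;R)\To\Hom(C_*(X),W)
\end{equation}
is a quasi-isomorphism for any complex $W$. It is multiplicative if $W$ is a differential graded algebra.

Let $B=NJ_R(G)$ for a free simplicial group $G$. Its filtration quotients are bounded below complexes of free modules, so tensoring with them preserves quasi-isomorphisms. By Lemma \ref{invariance}, the functor $D_B$ which sends a differential graded $R$-algebra $\A$ to the set of gauge orbits of $\MC(B\otimes\A)$ inverts quasi-isomorphisms. By the same lemma and \eqref{dualization}, $D_B(C^*(X;R))$ is naturally the set of gauge orbits of twisting cochains $C_*(X)\to B$.
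\end{remark}

\begin{proposition}\label{transfer}
For any marking $\alpha\colon H^*(X;R)\to H^*(Y;R)$ there is a morphism of simplicial algebras $J_R(GY)\to J_R(GX)$ such that the map on indecomposables $V_R(GY)\to V_R(GX)$ is a weak equivalence inducing $\alpha$ in reduced cohomology.
\end{proposition}

\begin{proof}
Fix a zigzag inducing $\alpha$. Together with \eqref{dualization}, it yields isomorphisms
\[H_*\Hom(C_*(X),W)\cong H_*\Hom(C_*(Y),W),\]
natural in the bounded below complex of free modules $W$. By Yoneda's lemma, they are given by composition with a chain homotopy equivalence $u\colon C_*(Y)\to C_*(X)$. The case $W=R$ shows that $u^*=\alpha$.

Let $B=NJ_R(GX)$. The bijection $D_B(C^*(X;R))\cong D_B(C^*(Y;R))$ induced by the zigzag takes the orbit of $t_X$ to the orbit of a twisting cochain $t\colon C_*(Y)\to B$. Reducing modulo $F^2$, i.e.~taking $W=NV_R(GX)$, we see that the linear part of $t$ is homotopic to that of $t_Xu$. The morphism corresponding to $t$ by Proposition \ref{represent} has the required properties.
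\end{proof}

\begin{definition}
The \emph{$c$-th stage} and the \emph{hull} of a reduced simplicial set $X$ are the classifying spaces
\[X_c=\Wbar\Pi(GX),\qquad \widehat X=\Wbar\hull_R(GX).\]
There are natural maps $X\to X_c\to\widehat X\to\Wbar V_R(GX)$. A class $\xi\in H^n(X;R)$, $n\geq1$, is a homotopy class of chain maps $NV_R(GX)\to R[n-1]$, so it defines a class in $H^n(\Wbar V_R(GX);R)$. We choose the sign so that its pull-back to $X$ is $\xi$, and we denote its pull-back to $X_c$ or $\widehat X$ by $\sigma_X(\xi)$.
\end{definition}

\begin{theorem}\label{hull_invariant}
For any marking $\alpha\colon H^*(X;R)\to H^*(Y;R)$ and any $c\geq1$, there is a homotopy equivalence $v\colon\widehat Y\to\widehat X$ such that $v^*\sigma_X=\sigma_Y\alpha$.
\end{theorem}

\begin{proof}
Propositions \ref{transfer} and \ref{stabilization} provide a homomorphism
\[\hull_R(GY)\To\hull_R(GY*P)\cong\hull_R(GX*P')\To\hull_R(GX)\]
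which covers a map $V_R(GY)\to V_R(GX)$ inducing $\alpha$. It is a weak equivalence by Remark \ref{elementary}. We obtain $v$ by applying $\Wbar$.
\end{proof}

\section{Homotopy types with a given cochain algebra}\label{main_section}

In this section $R=\Z$, unless we say otherwise. We fix a connected $\Z$-finite space $X$ such that $H^n(X;\Z)=0$ for $n>d$ and whose reduced homology is a direct sum of $b\geq 1$ homogeneous cyclic groups, possibly trivial.

\begin{definition}
A \emph{marked space} is a pair $(Y,\alpha)$ where $Y$ is a connected $\Z$-finite CW-complex and $\alpha\colon H^*(X;\Z)\to H^*(Y;\Z)$ is a marking. Two marked spaces $(Y,\alpha)$ and $(Y',\alpha')$ are \emph{equivalent} if there is a homotopy equivalence $w\colon Y'\to Y$ with $w^*\alpha=\alpha'$. They are \emph{$c$-equivalent} if there is a homotopy equivalence $v\colon Y'_c\to Y_c$ with $v^*\sigma_Y\alpha=\sigma_{Y'}\alpha'$.
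\end{definition}

Our first count needs no hypotheses on fundamental groups.

\begin{theorem}\label{stages}
There are at most $n_c(V_\Z(GX))$ classes of marked spaces under $c$-equivalence. This number is at most $K^{b^{c+1}}$, where $K$ only depends on $c$ and $d$. In particular, it bounds the number of isomorphism classes of groups $\pi_1Y/\Gamma_{c+1}\pi_1Y$ with $(Y,\alpha)$ a marked space.
\end{theorem}

\begin{proof}
Take any set of marked spaces $(Y_i,\alpha_i)$. We apply Proposition \ref{transfer} to the markings $\alpha_i^{-1}$, and then Proposition \ref{stabilization}. We get free simplicial groups $G=GX*P$ and $G_i=GY_i*P_i$ and isomorphisms $\hull_\Z(G_i)\cong\hull_\Z(G)$, hence lattices $j_i\colon G_i\to\hull_\Z(G)$. The composite
\[V_\Z(GY_i)\To V_\Z(G_i)\cong V_\Z(G)\To V_\Z(GX)\]
is a homotopy inverse of a map inducing $\alpha_i^{-1}$, so it induces $\alpha_i$.

If the lattices $j_i$ and $j_l$ are equivalent, we have weak equivalences over $V_\Z(GX)$
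\[\Pi(GY_i)\To\Pi(G_i)\cong\Pi(G_l)\longleftarrow\Pi(GY_l).\]
Hence $(Y_i,\alpha_i)$ and $(Y_l,\alpha_l)$ are $c$-equivalent. Since $V_\Z(G)\simeq V_\Z(GX)$, the first claim follows from Proposition \ref{count}. The second one follows from Lemma \ref{size}, because $\pi_jV_\Z(GX)=H_{j+1}(X;\Z)$. Finally, $\pi_1Y_c=\pi_1Y/\Gamma_{c+1}\pi_1Y$.
\end{proof}

In order to pass from stages to spaces, we use Curtis's connectivity theorem in the following weak form.

\begin{lemma}[\cite{Curtis}]\label{curtis}
If $G$ is a connected free simplicial group then $\pi_j\Gamma_kG=0$ whenever $k>2^{j+1}$.
\end{lemma}

Recall also that a simply connected CW-complex with the homology of $X$ is homotopy equivalent to a complex of dimension $\leq d$ with at most $2b$ cells of positive dimension \cite[Proposition 4C.1]{Hatcher}.

\begin{theorem}\label{main}
For each $d$ there is a constant $K$ such that, if $X$ is simply connected, there are at most $K^{b^d}$ equivalence classes of simply connected marked spaces. In particular, there are at most $K^{b^d}$ homotopy types of simply connected finite complexes $Y$ with $C^*(Y;\Z)$ quasi-isomorphic to $C^*(X;\Z)$.
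\end{theorem}

\begin{proof}
Let $c=2^{d+1}$. We have $n_c(V_\Z(GX))\leq K^{b^d}$ by Lemma \ref{size}. By Theorem \ref{stages}, it suffices to show that two $c$-equivalent simply connected marked spaces $(Y,\alpha)$ and $(Y',\alpha')$ are equivalent.

The homotopy fiber of $Y\to Y_c$ is $\Wbar\Gamma_{c+1}GY$, which is $(d+1)$-connected by Lemma \ref{curtis}. We can assume that $Y'$ has dimension $\leq d$. Hence the composite of $Y'\to Y'_c$ with a $c$-equivalence $v\colon Y'_c\to Y_c$ lifts up to homotopy to a map $w\colon Y'\to Y$. Pulling back the equation $v^*\sigma_Y\alpha=\sigma_{Y'}\alpha'$ to $Y'$ we obtain $w^*\alpha=\alpha'$. Thus $w$ is an isomorphism in integral cohomology, hence in homology since this is finitely generated. It is therefore a homotopy equivalence.
\end{proof}

\begin{remark}\label{models}
The hypothesis can be checked on smaller models. Two cochain algebras which share a minimal model in the sense of \cite{MM} are quasi-isomorphic, by the strictification theorem in \cite[\S7]{MM}. Hence each of these minimal models is realized by a uniformly bounded number of simply connected finite complexes.

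We can also use loop spaces, over any $R$. For $X$ simply connected, $C^*(X;R)$ is quasi-isomorphic to the dual of the bar construction on $C_*(\Omega X;R)$ \cite{FHT}, or on its Adams--Hilton model \cite{AH}. Spaces with quasi-isomorphic Adams--Hilton models therefore have quasi-isomorphic cochain algebras, and Theorems \ref{main} and \ref{large} apply to them.
\end{remark}

\begin{example}\label{lower}
Let $d\geq5$ and let $S$ be a wedge of $n$ two-dimensional spheres. By Hilton's theorem, $\pi_{d-1}S$ contains a direct sum of copies of $\pi_{d-1}S^{d-2}=\Z/2$, one for each basic product of length $d-3$. Their number $l$ is asymptotic to $n^{d-3}/(d-3)$. We attach $n$ cells of dimension $d$ to $S$ along elements of this subgroup. There are $2^{nl}$ choices.

The attaching maps have trivial Hurewicz image in the torsion-free group $H_*(\Omega S;\Z)$. Hence all the resulting complexes $Y$ have the same Adams--Hilton model as $X=S\vee\bigvee_nS^d$, and the same cochain algebra by Remark \ref{models}. The latter is quasi-isomorphic to $H^*(X;\Z)$, where products of positive degree classes vanish. Therefore any graded unit-preserving additive isomorphism $H^*(X;\Z)\cong H^*(Y;\Z)$ is a marking, e.g.~the one given by the cells. A cellular equivalence between two of these marked spaces restricts to a self-map of $S$ homotopic to the identity, and it is the identity on $\pi_d(Y,S)=H_d(Y;\Z)$, so the attaching maps coincide. Since $b=2n$, the exponent $b^d$ in Theorem \ref{main} cannot be replaced with $o(b^{d-2})$.
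\end{example}

\begin{example}\label{unbounded}
Fix $n\geq1$. For $k\in\Z$, let
\[Y_{(k)}=(S^3\vee S^4\vee S^5\vee S^6)\cup e^{11},\]
with attaching map $n[\iota_5,\iota_6]+k[\iota_5,[\iota_3,\iota_4]]$. The integral cohomology ring is torsion-free and independent of $k$. The substitution $\iota_6\mapsto\iota_6+\frac{k}{n}[\iota_3,\iota_4]$ shows that all $Y_{(k)}$ are rationally equivalent, by equivalences which preserve the integral cohomology.

Let $u_i\in H^i(Y_{(k)};\Z)$ be the generators. The Massey product $\langle u_5,u_3,u_4\rangle$ is $\pm ku_{11}$, with indeterminacy $n\Z\cdot u_{11}$, see \cite{UM}. Hence we have at least $n/2$ homotopy types, while $d=11$ and $b=5$ for all $n$. This shows that Theorem \ref{main} fails if we replace the cochain algebra with the rational homotopy type and the integral cohomology ring.
\end{example}

\section{Large primes}

In this section $p$ is a prime and $(p-1)!$ is invertible in $R$. If we take $c=p-1$ then $\kappa$ is a unit, so the hull is just a localization of the $c$-th stage. We have to estimate how well this stage approximates the space. Estimates of the following kind are familiar from Dwyer's tame homotopy theory \cite{Dwyer}. Given a simplicial module $W$, let $\nu(W)\leq\infty$ be the smallest $j$ with $\pi_jW\neq0$.

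\begin{lemma}\label{connectivity}
If $V$ is a degreewise free simplicial $R$-module with $\nu(V)\geq r\geq1$ then $\nu(L^k(V))\geq\min(kr,\,r+2p-3)$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Let $W$ be degreewise free with $\nu(W)\geq1$. Its exterior powers satisfy
\begin{equation}\label{exterior}
\textstyle\nu(\bigwedge^iW)\geq i\,\nu(W)\quad\text{for }1\leq i<p,\qquad \nu(\bigwedge^iW)\geq\nu(W)+i-1\quad\text{for }i\geq1.
\end{equation}
The first inequality holds because $\bigwedge^iW$ is then a natural direct summand of $W^{\otimes i}$. For the second one, $W$ is homotopy equivalent to the suspension of a degreewise free $W'$ which vanishes below degree $\nu(W)-1$. The d\'ecalage isomorphism \cite[I.4.3.2.1]{Illusie} identifies $\pi_j\bigwedge^iW$ with $\pi_{j-i}$ of the $i$-th divided power of $W'$.

We argue by induction on $k$. The case $k=1$ is clear. The free Lie algebra $L=L(V)$ has homology $V$ in degree $1$ and none in higher degrees. Hence, for $k\geq2$, the weight $k$ part of its Chevalley--Eilenberg complex is an exact sequence
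\[\textstyle 0\to(\bigwedge^kL)_k\to\cdots\to(\bigwedge^2L)_k\to L^k(V)\to0.\]
It suffices to show that $\nu((\bigwedge^iL)_k)+i-2\geq\min(kr,r+2p-3)$ for all $i\geq2$. The module $(\bigwedge^iL)_k$ is the direct sum of the tensor products
\[\textstyle U=\bigotimes_{j<k}\bigwedge^{i_j}L^j(V),\qquad \sum_ji_j=i,\qquad\sum_jji_j=k.\]
If all $i_j<p$, then $\nu(U)\geq\sum_ji_j\min(jr,r+2p-3)\geq\min(kr,r+2p-3)$ by \eqref{exterior} and induction. If some $i_j\geq p$, then $\nu(U)\geq r+p-1$ and $i\geq p$, so $\nu(U)+i-2\geq r+2p-3$.
\end{proof}

\begin{theorem}\label{large}
Let $X$ and $Y$ be $r$-connected finite complexes, $r\geq1$, of dimension at most $\min(rp+1,\,r+2p-2)$. Their localizations $X_R$ and $Y_R$ are homotopy equivalent if and only if the algebras $C^*(X;R)$ and $C^*(Y;R)$ are quasi-isomorphic. Moreover, any marking $H^*(X;R)\to H^*(Y;R)$ is induced by a homotopy equivalence $Y_R\to X_R$.
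\end{theorem}

\begin{proof}
Localization does not change the quasi-isomorphism type of $C^*(-;R)$, so it suffices to prove the last claim. Let $c=p-1$, $G=GX$, and $m=\min(rp,r+2p-3)$.

By Lemma \ref{graded}, the filtration quotients of $\hull_R(G)$ are the connected simplicial $R$-modules $L^k(V_R(G))=L^k(V_\Z(G))\otimes R$. Hence $\widehat X$ is simply connected and $R$-local, and $\Pi(G)\to\hull_R(G)$ induces an isomorphism on $\pi_*\otimes R$. In particular, $X\to\widehat X$ extends to a map $X_R\to\widehat X$ whose homotopy fiber $\Phi$ satisfies
\[\pi_{j+1}\Phi\cong\pi_j(\Gamma_pG)\otimes R.\]
By Lemma \ref{curtis}, $\pi_j\Gamma_pG=\pi_j(\Gamma_pG/\Gamma_nG)$ for large $n$. The last simplicial group has a finite filtration with quotients $L^k(V_\Z(G))$, $k\geq p$. Lemma \ref{connectivity} shows that $\pi_j(\Gamma_pG)\otimes R=0$ for $j<m$, i.e.~$\Phi$ is $m$-connected.

Given a marking $\alpha$, take $v\colon\widehat Y\to\widehat X$ as in Theorem \ref{hull_invariant}. Since $Y$ has dimension $\leq m+1$, the composite $Y\to\widehat Y\to\widehat X$ lifts up to homotopy to $w\colon Y\to X_R$. The equation $v^*\sigma_X=\sigma_Y\alpha$ implies that $w^*=\alpha$. Both spaces are $R$-finite, so $w$ is an isomorphism in $R$-homology, and it induces a homotopy equivalence $Y_R\to X_R$.
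\end{proof}

\begin{remark}
Let $d\geq 3$, $r=1$, and let $p$ be the smallest prime $\geq d-1$. We see that all the complexes counted in Theorem \ref{main} become homotopy equivalent after inverting $(d-2)!$. For $R=\Q$ we recover the topological corollary of \cite[Theorem A]{CPRW} for simply connected finite complexes. Anick's models \cite{Anick} work in a similar range of dimensions, but they carry a diagonal in addition to the product of $C_*(\Omega X;R)$. By Remark \ref{models}, in our range the diagonal is not needed to distinguish homotopy types.
\end{remark}

\begin{example}\label{sharp}
Let $r\geq2$, so the bound in Theorem \ref{large} is $r+2p-2$, and suppose that $p$ is not invertible in $R$. Consider
\[X=S^{r+1}\vee S^{r+2p-1},\qquad Y=S^{r+1}\cup_{\alpha_1}e^{r+2p-1},\]
where $\alpha_1$ is the first element of order $p$ in the homotopy of $S^{r+1}$. As in Example \ref{lower}, they have the same Adams--Hilton model, hence quasi-isomorphic cochain algebras. Their localizations are distinguished by the Steenrod operation $P^1$, or $Sq^2$ if $p=2$. The bound is therefore optimal. We have not determined the optimal bound for $r=1$.
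\end{example}

\section{Maps and manifolds}\label{maps_section}

We return to $R=\Z$. Both theorems in this section use the following elementary count.

\begin{lemma}\label{lifts}
Let $E\to B$ be a fibration with connected base and connected fiber $\Phi$. Let $X$ be a CW-complex of dimension $\leq d$ with $a$ cells of positive dimension. The fibers of $[X,E]\to[X,B]$ have at most $\max_{1\leq j\leq d}|\pi_j\Phi|^a$ elements.
\end{lemma}

\begin{proof}
It suffices to count the lifts of a given map up to vertical homotopy. There is only one over the vertices. A lift defined on the boundary of a $j$-cell has at most $|\pi_j\Phi|$ extensions to the cell, up to vertical homotopy relative to the boundary.
\end{proof}

\begin{theorem}\label{manifolds}
For each $d\geq5$ there is a constant $K$ with the following property. Let $M$ be a closed simply connected smooth $d$-manifold whose reduced homology is a direct sum of $b$ homogeneous cyclic groups. There are at most $K^{b^d}$ diffeomorphism types of closed simply connected smooth manifolds $M'$ admitting a marking $H^*(M;\Z)\to H^*(M';\Z)$ which preserves Pontryagin classes.
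\end{theorem}

\begin{proof}
By Theorem \ref{main}, it suffices to consider the marked manifolds $M'$ which are equivalent to a given one $M_0$. Each of them comes with a homotopy equivalence $w\colon M'\to M_0$ preserving Pontryagin classes. We bound the number of elements of the smooth structure set of $M_0$ with this property.

The Pontryagin classes define a rational equivalence $BSO\to\prod_{i\geq1}K(\Z,4i)$ between spaces of finite type. Its homotopy fiber is connected and has finite homotopy groups. By Lemma \ref{lifts}, there are at most $K_1^{b}$ possibilities for the stable bundle $(w^{-1})^*TM'$ over $M_0$. This bundle determines the image in $[M_0,BSO]$ of the normal invariant of $w$, which lies in $[M_0,G/O]$. The fiber $SG$ of $G/O\to BSO$ is also connected with finite homotopy groups, so there are at most $K_2^b$ normal invariants for each bundle. By the simply connected surgery exact sequence \cite{Browder}, at most $|bP_{d+1}|$ elements of the structure set have the same normal invariant. The numbers $K_1$, $K_2$, and $|bP_{d+1}|$ are finite and only depend on $d$.
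\end{proof}

The last theorem is an integral counterpart of the main result of \cite{CPRW2}, according to which, in characteristic zero, forgetting commutativity is faithful on homotopy categories.

\begin{theorem}\label{maps}
For each $d\geq1$ there is a constant $K$ with the following property. Let $X$ be a connected finite complex of dimension $\leq d$ with $a$ cells of positive dimension. Let $Y$ be a simply connected finite complex whose reduced homology is a direct sum of $b\geq 1$ homogeneous cyclic groups. At most $K^{ab^d}$ homotopy classes of maps $X\to Y$ induce any given morphism $C^*(Y;\Z)\to C^*(X;\Z)$ in the homotopy category of differential graded algebras.
\end{theorem}

\begin{proof}
We model $X$ by a reduced simplicial set and $Y$ by a $1$-reduced Kan complex. Let $c=2^{d+1}$, $J=J_\Z(GY)$, $B=NJ$, $\Pi=\Pi(GY)$, and $\hull=\hull_\Z(GY)$. Note that $B_0=0$. Suppose that $f,g\colon X\to Y$ induce the same morphism in the homotopy category of algebras. We first show that they become homotopic in $\widehat Y$.

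The functor $D_B$ of Remark \ref{functorD} factors through that homotopy category. Therefore $g^*t_Y=(1+\gamma)\cdot f^*t_Y$ for some degree $0$ map $\gamma\colon C_*(X)\to B$, which necessarily vanishes on the vertex. The reduced cylinder $X'=(X\times\Delta^1)/({*}\times\Delta^1)$ contains $X\vee X$. We extend $(0,\gamma)$ to a degree $0$ map $\gamma'\colon C_*(X')\to B$, and we let $1+\gamma'$ act on the pull-back of $f^*t_Y$ along the projection $X'\to X$. The result is a twisting cochain on $X'$ which restricts to $f^*t_Y$ and $g^*t_Y$ on the two ends. By Proposition \ref{represent}, it corresponds to a homomorphism $GX'\to1+J$ extending those induced by $f$ and $g$. Hence $f$ and $g$ become homotopic in $\Wbar(1+J)$.

Let $E_f$ and $E_g$ be the principal $\Pi$-bundles over $X$ classified by the composites of $f$ and $g$ with $Y\to\Wbar\Pi$. For any simplicial group $U\supset\Pi$, an isomorphism between the associated principal $U$-bundles is the same as a section of
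\[(E_f\times_XE_g)\times_{\Pi\times\Pi}U\To X,\]
where $\Pi\times\Pi$ acts on $U$ by left and right multiplication. We have just seen that there is a section for $U=1+J$. The equivariant simplicial map $\rho$ of Proposition \ref{retraction} turns it into a section for $U=\hull$. Thus $f$ and $g$ become homotopic in $\widehat Y=\Wbar\hull$.

It remains to bound the fibers of $[X,Y]\to[X,\widehat Y]$. By Lemma \ref{curtis}, the homotopy fiber of $Y\to\widehat Y$ has the same homotopy groups in degrees $\leq d$ as that of $Y_c\to\widehat Y$, which is the connected simplicial set $\hull/\Pi$. For $2\leq k\leq c$, the projection $\hull/\Pi\hull_{k+1}\to\hull/\Pi\hull_k$ is a principal fibration with group $Q_k(V_\Z(GY))$, and $\hull/\Pi\hull_2$ is a point. By Lemma \ref{size},
\[|\pi_j(\hull/\Pi)|\leq\prod_{k=2}^c|\pi_jQ_k(V_\Z(GY))|\leq K^{b^d},\qquad j\leq d,\]
with $K$ only depending on $d$. We conclude by Lemma \ref{lifts}.
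\end{proof}

\end{document}
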